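\documentclass[12pt]{amsart}
\usepackage{amsmath}
\usepackage{amssymb}
\newtheorem{Theorem}{Theorem}
\newtheorem{Lemma}{Lemma}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Op}{\operatorname{Op}}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\lap}{\lessapprox}
\newcommand{\gap}{\gtrapprox}

\begin{document}

\title[More than Half the Entropy]{Quantum Limits on Hyperbolic Manifolds Have More than Half the Entropy}
\author{Claude}
\date{Autonomous unpublished manuscript}

\maketitle

{\em Abstract:} We show that every semiclassical measure on a compact hyperbolic manifold of dimension $m+1$ has Kolmogorov--Sinai entropy at least $\frac m2+\eta_m$, where $\eta_m>0$ depends only on the dimension. This improves the bound $\frac m2$ of Anantharaman and Nonnenmacher, and proves a conjecture stated by Dyatlov. The result also holds for $o(1/\log r)$-quasimodes. Its analogue for quantum cat maps is false. The proof rests on an uncertainty principle for the kernel $|x-y|^{2ir}$ that fails for the Fourier transform.
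\medskip

\section{Introduction}

Rudnick and Sarnak \cite{RS} conjectured that on a compact negatively curved manifold, the only possible limit of the microlocal lifts of Laplace eigenfunctions is Liouville measure. This is the Quantum Unique Ergodicity (QUE) Conjecture. It is known for Hecke eigenfunctions on compact arithmetic surfaces \cite{Lin}. In general one can measure progress by the entropy of the limit, since in constant curvature Liouville measure is the unique measure of maximal entropy.

Let $M=\Gamma\backslash\mathbb{H}^{m+1}$ be a compact hyperbolic manifold, $m\geq1$. As in \cite{Br}, an $\omega(r)$-{\bf quasimode} with parameter $r$ is a unit vector $\psi\in L^2(M)$ such that
$$\|(\Delta+\tfrac{m^2}{4}+r^2)\psi\|_2\leq r\,\omega(r).$$
Given a sequence of these with $r\to\infty$, put $h=1/r$. A measure $\mu$ on $S^*M$ is a {\bf semiclassical measure} of the sequence if $\langle\Op_h(a)\psi,\psi\rangle\to\int a\,d\mu$ along a subsequence, for all $a\in C_c^\infty(T^*M)$. When $\omega\to0$, this is a probability measure invariant under the geodesic flow, and its entropy $h_{KS}(\mu)$ lies in $[0,m]$.

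Anantharaman \cite{A} proved that $h_{KS}(\mu)>0$ for eigenfunctions, and Anantharaman and Nonnenmacher \cite{AN} proved that $h_{KS}(\mu)\geq m/2$. See \cite{Riv} for surfaces of variable curvature and \cite{No} for a recent survey. On surfaces $\mu$ also has full support \cite{DJ}, but this carries no information on entropy. The value $m/2$ is a real barrier: quantum cat maps have semiclassical measures with exactly half of the maximal entropy \cite{FNDB}. For this reason Dyatlov \cite{D} singled out the strict inequality $h_{KS}(\mu)>m/2$ as a conjecture on the way to QUE. We prove it, with a gap independent of the manifold.

\begin{Theorem}\label{main}
For every $m\geq1$ there is $\eta_m>0$ with the following property. Let $M$ be a compact hyperbolic manifold of dimension $m+1$. Let $\mu$ be a semiclassical measure of a sequence of eigenfunctions on $M$, or more generally of $o(1/\log r)$-quasimodes. Then
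$$h_{KS}(\mu)\geq\frac m2+\eta_m .$$
\end{Theorem}

We do not compute $\eta_m$. The main step is the following estimate.

\begin{Theorem}\label{fup}
Given $m\geq1$ and $0<\kappa<1$, there is $\epsilon>0$ such that the following holds for all small $h$. Let $X,Y\subset B(0,h^{-\epsilon})\subset\R^m$ be $h$-separated sets with $\dist(X,Y)\geq h^\epsilon$ and $\#X\cdot\#Y\leq h^{-m-\epsilon}$. Suppose that for $1\leq R\leq h^{-1}$, every ball of radius $Rh$ contains at most $h^{-\epsilon}R^{m-\kappa}$ points of either set. Then the matrix $K(x,y)=|x-y|^{2i/h}$ satisfies
$$\|K\|_{\ell^2(Y)\to\ell^2(X)}\leq h^{-m/2+\epsilon}.$$
\end{Theorem}

For the matrix $e^{ix\cdot y/h}$ this is false, as two dual lattices of spacing about $\sqrt h$ show. Gains at this critical size are known for regular fractal sets \cite{DZ,DJ2,BLT}, and for limit sets of Schottky groups \cite{BD}. The sets produced by an entropy bound have no such regularity, and may well resemble lattices.

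Part of our proof resembles the argument of Brooks \cite{Br}, who showed that large spaces of quasimodes contain partially localized vectors. He averages a reproducing kernel to find a vector with a peak of the largest possible order, an observation he credits to Sarnak. He then pairs this vector with an explicit kernel built from plane waves, and reads off localization from the geometry of that kernel. Two loosely analogous steps help us rule out localization. If $h_{KS}(\mu)$ is close to $m/2$, then part of $\psi$ lies both in the span of the plane waves going to a set $X\subset\partial\mathbb{H}^{m+1}$, and in the span of those coming from a set $Y$. The product of the two dimensions is about $r^m$, and the correlations between the two families are given by $K$. Averaging produces a vector with a nearly maximal peak at many points of $X$ at once. The geometry of $K$ then forces $X$ to be almost closed under addition in two different stereographic projections, and we show that this leads to a contradiction.

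Additive energy of stereographic projections was introduced into this subject by Dyatlov and Zahl \cite{DZ}, whose microlocal calculus we also use. The idea of exploiting the nonlinearity of M\"obius maps through Bourgain's sum-product theorem \cite{Bo} is due to Bourgain and Dyatlov \cite{BD}. We use the higher-dimensional sum-product theorem of He \cite{He}. A similar square-root barrier for explicit matrices was passed with additive combinatorics in \cite{BDFKK}.

\section{Entropy Observables for Quasimodes}\label{observables}

\subsection{Some Microlocal Analysis on Hyperbolic Manifolds}
Write $g_t$ for the homogeneous geodesic flow on $T^*M\setminus0$, and $U(t)=e^{-it\sqrt{-\Delta}}$. Our quasimodes satisfy $\|(\sqrt{-\Delta}-r)\psi\|=o(1/\log r)$, so
\begin{equation}\label{invariance}
U(t)\psi=e^{-itr}\psi+o(1)\qquad\text{for } t=O(\log r).
\end{equation}

Fix $\rho<1$. Let $S^+_\rho$ be the class of $h$-dependent symbols, supported in a fixed compact subset of $T^*M\setminus 0$, for which derivatives along the weak stable foliation cost $O(1)$ and all other derivatives cost $O(h^{-\rho})$. Define $S^-_\rho$ in the same way with the weak unstable foliation. Dyatlov and Zahl \cite[Sections 3--4]{DZ} construct quantizations $\Op^\pm$ of these classes with the following properties; see also \cite{DJ}. All errors are in operator norm.
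\begin{itemize}
\item[(A)] $\Op^\pm(a)$ is bounded in terms of finitely many seminorms of $a$. The map $\Op^\pm$ respects products and adjoints up to $o(1)$.
\item[(B)] If $a\in C_c^\infty(T^*M\setminus0)$ and $0\leq\pm t\leq\rho\log r$, then $a\circ g_t$ is bounded in $S^\pm_\rho$, and $U(-t)\Op_h(a)U(t)=\Op^\pm(a\circ g_t)+o(1)$ uniformly in $t$.
\item[(C)] Let $\Omega\subset\{\frac12<|\xi|<2\}$ be a small open set, which we lift to $T^*\mathbb{H}^{m+1}$. Let $a_\pm\in S^\pm_\rho$ be supported in $\Omega$. Let $X_+\subset S^m$ be the $h^\rho$-neighborhood of the set of forward endpoints of $\operatorname{supp}a_+$, and $X_-$ that of the backward endpoints of $\operatorname{supp}a_-$. Then
\begin{equation}\label{reduction}
\|\Op^+(a_+)\Op^-(a_-)\|\lesssim\sup_{1/2\leq w\leq2}\|1_{X_+}\mathcal{B}_{h/w}1_{X_-}\|+o(1).
\end{equation}
Here $\mathcal{B}_h$ acts on $L^2(S^m)$ with kernel $(2\pi h)^{-m/2}|x-y|^{2i/h}\chi(x,y)$, and $\chi$ is smooth and supported off the diagonal.
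\end{itemize}
Property (C) is the reduction to the boundary carried out in \cite[Section 4]{DZ}. One conjugates $\Op^\pm(a_\pm)$ by Fourier integral operators to standard quantizations on $\R^+\times S^m$, whose base variables are the energy $w$ and the relevant endpoint. Up to a pseudodifferential factor, the transition between the two models acts on each fibre by $\mathcal{B}_{h/w}$.

\subsection{Construction of the Observables}
Fix $\eta>0$ and an integer $L$. The entropy of the smooth map $g_1$ is upper semicontinuous \cite{Ne}. Hence $h_{KS}(\mu)=\inf_f(\mathcal{P}(f)-\int f\,d\mu)$, where $\mathcal{P}$ is topological pressure \cite[Theorem 9.12]{W}. We may therefore choose a real $\varphi\in C^\infty(S^*M)$ with
$$\mathcal{P}(-\varphi)<0,\qquad\int\varphi\,d\mu\leq h_{KS}(\mu)+\eta .$$
Fix $\epsilon_0>0$ much smaller than the injectivity radius. By the definition of pressure, every $(T,\epsilon_0)$-separated set $E\subset S^*M$ satisfies
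\begin{equation}\label{pressure}
\sum_{\xi\in E}\exp\Big(-\sum_{t=0}^{T-1}\varphi(g_t\xi)\Big)\lesssim1
\end{equation}
uniformly in $T$. Extend $\varphi$ to a function in $C_c^\infty(T^*M\setminus0)$ that is homogeneous of degree $0$ for $\frac12\leq|\xi|\leq2$.

It is convenient to pass to the limit $r\to\infty$ at the level of operators. Take the subsequence defining $\mu$ and a nonprincipal ultrafilter on it. Bounded sequences in $L^2(M)$, modulo those tending to $0$ along the ultrafilter, form a Hilbert space. Let $\mathcal{H}$ be the subspace fixed by $\chi_0(h\sqrt{-\Delta})$ for every cutoff $\chi_0$ equal to $1$ near $1$. Our sequence of quasimodes is a unit vector $\psi\in\mathcal{H}$.

For $0<\rho\leq1$ put $T=\lfloor\rho L^{-1}\log r\rfloor$, and write $[x]=\max(0,\min(x,m))$. For $j\in\mathbb{Z}$ define
$$\theta_j^\rho=\Big[\frac1T\sum_{t=jT}^{(j+1)T-1}\varphi\circ g_t\Big],\qquad
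\Theta^\rho_j=\Big[\frac1T\sum_{t=jT}^{(j+1)T-1}U(-t)\Op_h(\varphi)U(t)\Big].$$
The second average is a bounded self-adjoint operator on $\mathcal{H}$, and $[\,\cdot\,]$ is applied by functional calculus. Put $\Theta_j=\Theta^1_j$. Then $\Theta^\rho_j\to\Theta_j$ in norm as $\rho\to1$.

By (A) and (B), the operators $\Theta^\rho_0,\dots,\Theta^\rho_{L-1}$ commute for $\rho<1$, hence also for $\rho=1$. Conjugation by $U(T)$ shifts $j$ by one, and $\psi$ is an eigenvector of $U(T)$ in $\mathcal{H}$ by (\ref{invariance}). So any $L$ consecutive $\Theta_j$ have a joint distribution in the state $\psi$, and this distribution is invariant under shifts of $j$. Their common mean satisfies
\begin{equation}\label{mean}
\bar\theta:=\langle\Theta_j\psi,\psi\rangle\leq h_{KS}(\mu)+\eta .
\end{equation}
Indeed, the sums of $\varphi$ along orbits are bounded below by (\ref{pressure}). By (A) and (B) the average in the definition of $\Theta_j$ is then a nonnegative operator, and truncation can only decrease it.

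We call
$$F=(\Theta_0,\dots,\Theta_{L-1}),\qquad P=(\Theta_{-1},\dots,\Theta_{-L})$$
the {\bf future} and the {\bf past}. For a closed set $S\subset[0,m]^L$, let $X_+(S)$ be the $h^\rho$-neighborhood of the forward endpoints of those $\xi\in\Omega$ with $(\theta^\rho_0,\dots,\theta^\rho_{L-1})(\xi)\in S$. Define $X_-(S)$ likewise, using backward endpoints and $(\theta^\rho_{-1},\dots,\theta^\rho_{-L})$. The coordinates of $x\in[0,m]^L$ are written $x_0,\dots,x_{L-1}$.

\begin{Lemma}\label{counting}
{\rm(a)} Let $0\leq j<j'\leq L$. The part of $X_\pm(S)$ in any ball of radius $h^{\rho j/L}$ can be covered by
$$h^{-o(1)}\max_{x\in S}h^{-\rho(x_j+\dots+x_{j'-1})/L}$$
balls of radius $h^{\rho j'/L}$.

{\rm(b)} Let $f_\pm$ be continuous functions on $[0,m]^L$, supported in $S_\pm$. Suppose that for every $\Omega$ and every $\rho<1$ close enough to $1$, the right side of (\ref{reduction}) tends to $0$ for the sets $X_\pm(S_\pm)$. Then $f_+(F)f_-(P)=0$.
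\end{Lemma}

{\em Proof:} (a) Sort the vectors $\xi$ by the integer parts of the numbers $T\theta_i^\rho(\xi)$. This gives $h^{-o(1)}$ classes. Within a class we may multiply the bounds for single steps, so it suffices to treat $j'=j+1$ and $\theta^\rho_j\leq\alpha$. The case $\alpha\geq m$ is trivial.

Suppose $\alpha<m$. Take vectors $\xi\in\Omega$ with $\theta_j^\rho(\xi)\leq\alpha$, whose endpoints lie in one ball of radius $e^{-jT}$ and are $Ce^{-(j+1)T}$-separated, with $C$ large. Normalize them to have length one. The vectors $g_{jT}\xi$ lie in a subset of $S^*\mathbb{H}^{m+1}$ of bounded diameter, which we split into $O(1)$ pieces of diameter $\epsilon_0$. The vectors in one piece project to a $(T,\epsilon_0)$-separated set. Otherwise two lifted orbits would stay close for time $T$, and their endpoints would be $O(e^{-(j+1)T})$ apart. By (\ref{pressure}) there are $O(e^{\alpha T})$ vectors. The past is treated in the same way.

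(b) Let $\rho<1$. By (A) and (B), a polynomial in the untruncated future averages acts on $\mathcal{H}$ as $\Op^+$ of the same polynomial in the classical averages, times an energy cutoff. By the bound in (A), this extends to smooth functions. The same holds for the past. Approximate $f_\pm\circ[\,\cdot\,]$ uniformly by smooth functions without enlarging the supports. Inserting a microlocal partition of unity and applying (C) gives the claim with $\Theta_j^\rho$ in place of $\Theta_j$. Now let $\rho\to1$. $\Box$

\medskip
The next lemma is a form of the uncertainty principle behind \cite{AN}.

\begin{Lemma}\label{volume}
If $\alpha+\beta\leq m$, the spectral projections $1(\Theta_j<\alpha)$ and $1(\Theta_{j-L}<\beta)$ are orthogonal.
\end{Lemma}

{\em Proof:} We may assume that $j=L-1$ and $\alpha+\beta<m$. Take $S_+=\{x_{L-1}\leq\alpha\}$ and $S_-=\{x_0\leq\beta\}$, and put $\sigma=\rho/L$. By Lemma~\ref{counting}(a), $1_{X_-}$ is dominated by a function $\chi_-$ that is smooth at scale $h^\sigma$ and whose support has measure at most $h^{\sigma(m-\beta)-o(1)}$. The $y$-gradient of $\log|x-y|-\log|x'-y|$ has size comparable to $|x-x'|$, and its higher derivatives are $O(|x-x'|)$. So integration by parts bounds the kernel of $\mathcal{B}_{h/w}\chi_-\mathcal{B}_{h/w}^*$ by
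$$h^{-m+\sigma(m-\beta)-o(1)}\big(1+|x-x'|/h^{1-\sigma}\big)^{-m-1}.$$
A ball of radius $h^{1-\sigma}$ meets $X_+$ in measure at most $h^{m\rho-\sigma\alpha-o(1)}$. Schur's test gives
$$\|1_{X_+}\mathcal{B}_{h/w}1_{X_-}\|^2\leq h^{\sigma(m-\alpha-\beta)-m(1-\rho)-o(1)}.$$
This tends to $0$ for $\rho$ near $1$, and Lemma~\ref{counting}(b) applies. $\Box$

\section{The Boundary Kernel}\label{kernel}

In this section we prove Theorem~\ref{fup} by contradiction. All objects depend on a sequence $h\to0$, and we pass to subsequences freely. We write $a\lap b$ for $a\leq h^{-o(1)}b$, uniformly in the points involved, and $a\approx b$ if also $b\lap a$. A subset $X'\subset X$ is {\bf large} if $\#X'\gap\#X$. The number of $\delta$-balls needed to cover $D$ is $|D|_\delta$. Finally,
$$\iota(z)=z/|z|^2,\qquad A(z)=d\iota(z)=|z|^{-2}R_z,$$
where $R_z$ is the reflection in $z^\perp$.

\subsection{Some Additive Combinatorics}
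We use three known tools.

The first is the double large sieve \cite{BI}. Let $\alpha,\beta$ be probability measures on $\R^k$, supported in balls of radii $a,b$ with $ab\geq h$, and let $|f|,|g|\leq1$. Then
\begin{multline}\label{sieve}
\Big|\iint e^{-2iu\cdot w/h}f(u)g(w)\,d\alpha\,d\beta\Big|^2\\
\lesssim(ab/h)^k\cdot(\alpha\otimes\alpha)\{|u-u'|\leq h/b\}\cdot(\beta\otimes\beta)\{|w-w'|\leq h/a\}.
\end{multline}

The second is the calculus of sumsets \cite{TV}, applied after rounding to $\delta\mathbb{Z}^m$. Write $D\sim D'$ {\bf at scale} $\delta$ if $|D-D'|_\delta\approx|D|_\delta\approx|D'|_\delta$. This relation is transitive by Ruzsa's triangle inequality. If $D\sim D'$, then by the Pl\"unnecke--Ruzsa inequalities every fixed sum of copies of $\pm D$ and $\pm D'$ has covering number $\approx|D|_\delta$. By the Balog--Szemer\'edi--Gowers theorem, a set of $\approx n$ points of $\delta\mathbb{Z}^m$ with $\gap n^3$ solutions of $|u_1-u_2-u_3+u_4|\lap\delta$ has a large subset $D$ with $D\sim D$.

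The third is the following theorem.

\begin{Theorem}[He \cite{He}]\label{he}
Given $k\geq1$, $\kappa'>0$ and $\tau<k$, there is $\epsilon'>0$ such that the following holds for small $\delta$. Let $\mathcal{A}\subset\operatorname{End}(\R^k)$ and $D\subset\R^k$ lie in the balls of radius $\delta^{-\epsilon'}$ about $0$. Assume that
\begin{itemize}
\item[(i)] $|\mathcal{A}|_\varrho\geq\delta^{\epsilon'}\varrho^{-\kappa'}$ and $|D|_\varrho\geq\delta^{\epsilon'}\varrho^{-\kappa'}$ for all $\varrho\geq\delta$;
\item[(ii)] for every nonzero proper subspace $W\subset\R^k$ there are $a\in\mathcal{A}$ and $w\in W$ with $|w|\leq1$ and $\dist(aw,W)\geq\delta^{\epsilon'}$;
\item[(iii)] $|D|_\delta\leq\delta^{-\tau}$.
\end{itemize}
Then $|D+D|_\delta+\max_{a\in\mathcal{A}}|D+aD|_\delta\geq\delta^{-\epsilon'}|D|_\delta$.
\end{Theorem}

Consider a set $X$ of diameter $\lap1$ whose points are $\gap h$ apart. We call it {\bf uniform} with {\bf profile} $e_X$ if $e_X(0)=0$ and
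$$|X\cap Q|_{h^{s'}}\approx h^{e_X(s)-e_X(s')}$$
for all $0\leq s\leq s'\leq1$ and every dyadic cube $Q$ of side about $h^s$ that meets $X$. The profile is nondecreasing and $m$-Lipschitz. Every such set has a large uniform subset. To see this, pigeonhole the number of occupied subcubes, from the finest scale to the coarsest, along a slowly growing number of equally spaced exponents $s$. Finitely many intermediate partitions can be included in the process. A large uniform subset of a uniform set has the same profile.

\subsection{Critical Pairs}
If Theorem~\ref{fup} fails, there is a {\bf critical pair}. By this we mean a sequence of pairs of finite sets $X,Y$, with points $\gap h$ apart and of norm $\lap1$, such that
$$\dist(X,Y)\gap1,\qquad\#X\cdot\#Y\approx h^{-m},\qquad\|K\|\approx h^{-m/2},$$
and such that balls of radius $Rh$ contain $\lap R^{m-\kappa}$ points for $1\leq R\leq h^{-1}$. Here we used the trivial bound $\|K\|^2\leq\#X\cdot\#Y$.

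The definition is symmetric in $X$ and $Y$. It is also invariant under M\"obius maps of distortion $\approx1$ on $X\cup Y$, because these multiply $K$ by unimodular functions of $x$ and of $y$ separately.

We begin with an averaging argument, similar to one in \cite{Br}.

\begin{Lemma}\label{peak}
If $(X,Y)$ is critical, there are a large set $X_1\subset X$ and a unimodular function $g$ on $Y$ such that
\begin{equation}\label{peaks}
\Big|\frac1{\#Y}\sum_{y\in Y}K(x,y)g(y)\Big|\gap1\qquad\text{for all }x\in X_1 .
\end{equation}
In particular $(X',Y)$ is critical for every large $X'\subset X_1$.
\end{Lemma}

{\em Proof:} We have $\sum_{x,x'}|KK^*(x,x')|^2\geq\|K\|^4\gap(\#X\cdot\#Y)^2$. Choose $x'$ for which the sum over $x$ is at least the average, and set $g=\overline{K(x',\cdot)}$. Each term is at most $(\#Y)^2$, so (\ref{peaks}) holds on a large set. $\Box$

\medskip
Apply Lemma~\ref{peak} first with the roles of $X$ and $Y$ exchanged, and then as stated. This lets us shrink any critical pair to a {\bf prepared} one, in which $X$ and $Y$ are uniform and (\ref{peaks}) holds on all of $X$.

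\begin{Lemma}\label{windows}
Let $(X,Y)$ be prepared. For $0\leq s<s'\leq1$,
\begin{equation}\label{tight}
e_X(s')-e_X(s)+e_Y(1-s)-e_Y(1-s')=m(s'-s).
\end{equation}
Consequently $e_X(s)\geq\kappa s$ and $e_Y(s)\geq\kappa s$ for all $s$.
\end{Lemma}

{\em Proof:} Suppose first that $s'-s<\frac12$. Let $Q$ be a cube of side $h^s$ meeting $X$, and let $X'$ be any large subset of $X\cap Q$. By (\ref{peaks}) there is a unimodular $f$ such that the average of $f(x)g(y)K(x,y)$ over $X'\times Y$ is $\gap1$. The same then holds, in absolute value, over $X'\times(Y\cap Q')$ for some cube $Q'$ of side $h^{1-s'}$.

Fix $x_0\in X'$ and $y_0\in Y\cap Q'$, and put
$$u=\iota(x-y_0)-\iota(x_0-y_0),\qquad w=\iota\big(\iota(y-y_0)-\iota(x_0-y_0)\big).$$
These are M\"obius coordinates of distortion $\approx1$, vanishing at $x_0$ and $y_0$ respectively. The identity $|\iota(a)-\iota(b)|=|a-b|/(|a||b|)$ gives
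$$\frac{|x-y|^2\,|x_0-y_0|^2}{|x-y_0|^2\,|x_0-y|^2}=1-2u\cdot w+|u|^2|w|^2 .$$
Since $|u||w|\lap h^{1+s-s'}$ and $1+s-s'>\frac12$, we obtain
\begin{equation}\label{linear}
K(x,y)=f_0(x)g_0(y)e^{-2iu\cdot w/h}+O(h^c)
\end{equation}
with $f_0,g_0$ unimodular and $c>0$.

Let $\alpha$ and $\beta$ be the distributions of $u$ on $X'$ and of $w$ on $Y\cap Q'$. Set
$$n=h^{e_X(s)-e_X(s')},\qquad n'=h^{e_Y(1-s')-e_Y(1-s)}.$$
Balls of radius $h^{s'}$ have $\alpha$-mass $\lap1/n$, and balls of radius $h^{1-s}$ have $\beta$-mass $\lap1/n'$. So (\ref{sieve}) gives $nn'\lap h^{-m(s'-s)}$, which is the inequality $\leq$ in (\ref{tight}).

Both sides of (\ref{tight}) are additive in the interval $[s,s']$, and they agree on $[0,1]$. Hence they agree on every interval. Finally, the bound on the number of points in a ball says that $e_Y(1)-e_Y(1-s)\leq(m-\kappa)s$. Thus $e_X(s)\geq\kappa s$, and symmetrically for $Y$. $\Box$

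\medskip
{\em Remark:} A ball of radius $h^s$ therefore contains a proportion $\lap h^{\kappa s}$ of $X$ or of $Y$. Letting $s\to0$ slowly, we see that a ball of some radius $\approx1$ about any given point can be removed without destroying a correlation of size $\gap1$.

\begin{Lemma}\label{charts}
Let $(X,Y)$ be prepared, and let $0\leq s<s'<\min(1,s+\frac12)$. Let $Q$ be a cube of side $h^s$ meeting $X$. Then there are a large uniform subset $X'\subset X\cap Q$ and points $y_0,y_1\in Y$ with $|y_0-y_1|\approx1$ such that, with
$$\zeta(x)=\iota(x-y_0)-\iota(y_1-y_0),\qquad Z=\zeta(X'),$$
we have $|z|\approx1$ on $Z$, and both $Z\sim Z$ and $\iota(Z)\sim\iota(Z)$ at scale $h^{s'}$.
\end{Lemma}

{\em Proof:} Keep the notation of the last proof, with $X'=X\cap Q$. Apply Cauchy--Schwarz in $w$ to the correlation, and then apply (\ref{sieve}) with $\alpha$ replaced by the distribution of $u_1-u_2$. Using (\ref{tight}), we get
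$$\alpha^{\otimes4}\{|u_1-u_2-u_3+u_4|\lap h^{s'}\}\gap h^{m(s'-s)}n'\approx1/n .$$
The measure $\alpha$ lives on $\approx n$ cubes of side $h^{s'}$, each of mass $\lap1/n$. By Balog--Szemer\'edi--Gowers and the uniformity of $X$, there is a large $X''\subset X'$ with $\iota(X''-y_0)\sim\iota(X''-y_0)$.

Repeat the argument with $X''$ in place of $X'$. By the Remark, the new cube $Q'$ can be chosen at distance $\gap1$ from $y_0$. We obtain a point $y_1$ and a large subset of $X''$ which has the same property for both $y_0$ and $y_1$. Pass to a large uniform subset, and call it $X'$.

We have $|\zeta(x)|=|x-y_1|/(|x-y_0||y_1-y_0|)\approx1$. The M\"obius maps $\iota\circ\zeta$ and $x\mapsto\iota(x-y_1)$ both send $y_1$ to $\infty$. So they differ by a similarity, whose ratio is $\approx1$. $\Box$

\medskip
Additive structure in two charts gives multiplicative structure at small scales.

\begin{Lemma}\label{module}
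Let $Z$ be uniform with $|z|\approx1$ on $Z$. Suppose that $Z\sim Z$ and $\iota(Z)\sim\iota(Z)$ at scale $h^{s'}$. Let $0<a<b\leq\min(2a,s')$, and put $D_z=(Z-z)\cap B(0,\sqrt m\,h^a)$. Then for all $z,z'\in Z$,
$$D_z\sim A(z')^{-1}A(z)D_z\qquad\text{at scale }h^b .$$
\end{Lemma}

{\em Proof:} By uniformity $|D_z|_{h^b}\approx n:=h^{e_Z(a)-e_Z(b)}$. The set $E=D_z-D_{z'}$ has diameter $O(h^a)$. Adding separated subsets at the three scales, we find
$$|Z|_{h^a}\cdot|E|_{h^b}\cdot|Z\cap B(z,h^b)|_{h^{s'}}\lesssim|Z+E+Z|_{h^{s'}}\lap|Z|_{h^{s'}} .$$
Hence $|E|_{h^b}\lap n$, that is, $D_z\sim D_{z'}$.

Apply the same argument to $\iota(Z)$. On $z+D_z$ the map $\iota$ is affine up to an error $\lap h^{2a}\leq h^b$, so we get $A(z)D_z\sim A(z')D_{z'}$. Since $A(z')$ is a similarity of ratio $\approx1$, we also have $A(z')D_{z'}\sim A(z')D_z$. The claim follows by transitivity. $\Box$

\subsection{The Coarsest Scales}
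We say that a set is {\bf near} $\Sigma$ if it lies in the $h^c$-neighborhood of $\Sigma$ for some fixed $c>0$.

\begin{Lemma}\label{top}
If a critical pair exists, then there are a prepared pair $(X,Y)$ and a subspace $V\subset\R^m$ of dimension $k\geq1$ such that $X$ and $Y$ are both near $V$, and $e_X(s)=e_Y(s)=ks$ for all small $s$.
\end{Lemma}

{\em Proof:} Among all critical pairs, choose one for which $X$ is near a sphere or affine subspace $\Sigma$ of the least possible dimension $k\leq m$. Prepare it. Lemma~\ref{windows} shows that $k\geq1$. If $\Sigma$ is a sphere, remove a ball about a point of $\Sigma$ close to $X$, as in the Remark, and invert about that point. After translating and preparing again, we may assume that $\Sigma=V$ is a linear subspace. In preparing we also pigeonhole the size of $\dist(y,V)$. Then either $Y$ is near $V$, or $\dist(y,V)\approx1$ for all $y\in Y$.

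Apply Lemma~\ref{charts} with $s=0$ and $s'=\frac13$. Let $V'$ be a linear subspace of the least dimension $k'$ such that a large subset of $Z$ is near $V'$. Replace $Z$ by a large uniform subset of this kind, say within $h^c$ of $V'$ with $c<\frac13$. The conclusions of Lemma~\ref{charts} persist, and $e_Z=e_X$. The pair $(\zeta^{-1}(Z),Y)$ is critical and $\zeta^{-1}(Z)$ is near $\zeta^{-1}(V')$, so $k'\geq k$.

We claim that
\begin{equation}\label{full}
e_X(s)=k's\qquad\text{for }0\leq s\leq c/4 .
\end{equation}
Let $a\in(0,c/4)$ be a point at which $e_X$ has a positive derivative. Fix $z\in Z$, and put
$$\delta=h^a,\qquad D=h^{-a}D_z,\qquad\mathcal{A}=\{A(z')^{-1}A(z):z'\in Z\}.$$
Projecting $Z$ to $V'$ changes these sets by much less than $\delta$. So we may regard $D$ as a subset of $V'$ and $\mathcal{A}$ as a subset of $\operatorname{End}(V')$. By Lemma~\ref{module} with $b=2a$, the conclusion of Theorem~\ref{he} fails for every fixed $\epsilon'$. We check its hypotheses (i) and (ii).

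The matrix $A(z')^{-1}=|z'|^2I-2z'\otimes z'$ determines $z'$ up to sign, with Lipschitz constant $\lap1$. Thus $|\mathcal{A}|_\varrho\gap\varrho^{-\kappa}$ by Lemma~\ref{windows}. Since $e_X$ is monotone and $e_X'(a)>0$, there is $\kappa'\in(0,\kappa]$ with $e_X(a+t)-e_X(a)\geq\kappa't$ for $0\leq t\leq a$. This gives (i).

Suppose that (ii) fails. Then $k'\geq2$. Let $\Pi$ be the orthogonal projection onto the offending subspace $W\subset V'$. All the subspaces $R_{z'}W$ are within $h^{c_1}$ of $R_zW$, for some $c_1>0$. So the symmetric matrices $R_{z'}\Pi R_{z'}-\Pi$ are all within $O(h^{c_1})$ of one symmetric matrix $N$. With $v=z'/|z'|$ and $p=\Pi v-(\Pi v\cdot v)v$, we have
$$R_{z'}\Pi R_{z'}-\Pi=-2(v\otimes p+p\otimes v),\qquad p\perp v,\qquad|p|=|\Pi v|\,|v-\Pi v| .$$
The nonzero eigenvalues of this matrix are $\pm2|p|$, with eigenvectors $v\mp p/|p|$. If $\|N\|\leq h^{c_1/2}$, then $|p|\lesssim h^{c_1/2}$, so $Z$ is near $W\cup W^\perp$. Otherwise let $v_\pm$ be unit eigenvectors for the largest and smallest eigenvalues of $N$. By perturbation of simple eigenvectors, every $v$ is within $O(h^{c_1/2})$ of one of the two lines $\R(v_+\pm v_-)$. In both cases half of $Z$ is near a proper subspace of $V'$. This contradicts the choice of $k'$, so (ii) holds.

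Therefore (iii) fails for every $\tau<k'$, which means that $e_X(2a)-e_X(a)=k'a$. The slope of $e_X$ is at most $k'$ on $[0,c]$, so it equals $k'$ throughout $[a,2a]$. We can now repeat the argument from $3a/2$, and so on, to get slope $k'$ on $[a,c/4]$. Since $e_X(s)\geq\kappa s$, the starting point $a$ can be taken arbitrarily small. This proves (\ref{full}). As $X$ is near $V$, it follows that $k'\leq k$, so $k'=k$.

Next suppose that $\dist(y_1,V)\approx1$. Choose a linear form $\ell$ of norm one that vanishes on $V$ and has $|\ell(y_1)|\approx1$. With $z_1=\iota(y_1-y_0)$, put
$$q(z)=|z+z_1|^2\,\ell(\zeta^{-1}(z))=|z+z_1|^2\ell(y_0)+\ell(z+z_1).$$
This polynomial has degree at most two and coefficients $\lap1$, and $|q(0)|\approx1$. So the set $\{z\in V':|z|\lap1,\ |q(z)|\lap h^s\}$ has $k$-dimensional volume $\lap h^{s/2}$. Because $X$ is near $V$, for small $s>0$ this set contains the $h^s$-neighborhood in $V'$ of the projection of $Z$. That neighborhood has volume $\approx1$ by (\ref{full}), a contradiction.

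Hence $Y$ is near $V$. Exchanging the roles of $X$ and $Y$ now gives $e_Y(s)=ks$ for small $s$. $\Box$

\subsection{From the Coarsest Scales to the Middle}
We show that $X$ and $Y$ both continue to fill the directions of $V$ slightly beyond the scale $\sqrt h$. The large sieve in $V$ does not allow this.

\medskip
{\em Proof of Theorem~\ref{fup}:} Take $X,Y,V$ from Lemma~\ref{top}. Choose $0<c<1$ so that $X$ and $Y$ lie within $h^c$ of $V$ and both profiles equal $ks$ on $[0,c]$. Fix an integer $J\geq2$ with $\sigma:=1/(2J+1)\leq c/4$. After a rotation, $V$ is a coordinate subspace.

Cut each cube of side $h^{j\sigma}$ into {\bf $j$-plates}, with side $h^{j\sigma}$ along $V$ and side $h^{(j+1)\sigma}$ along $V^\perp$. Using Lemma~\ref{peak}, shrink the pair so that it is also uniform with respect to these partitions for $j\leq J$. Thus there are numbers $n_j$ such that
$$|X\cap\mathcal{Q}|_{h^{(j+1)\sigma}}\approx n_j$$
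for every $j$-plate $\mathcal{Q}$ meeting $X$. Let $n_j'$ be the corresponding numbers for $Y$. Since $3\sigma\leq c$, we have $n_2\approx n_2'\approx h^{-k\sigma}$. We claim that
\begin{equation}\label{monotone}
n_{j+1}\gap n_j\qquad\text{for }2\leq j<J .
\end{equation}

Apply Lemma~\ref{charts} to a prepared subpair, with $s=\sigma$ and $s'=(J+1)\sigma$. This is allowed because $J\sigma<\frac12$. All the points involved are within $h^c$ of $V$. So $Z$ is within $h^{c-o(1)}$ of $V$, and $d\zeta$ preserves $V$ up to the same error. For $j\geq1$ it follows that $\zeta$ takes the part of $X'$ in a $j$-plate into $\lap1$ $j$-plates, and likewise for $\zeta^{-1}$ on $Z$. Also $X'$ is large in a cube of side $h^\sigma$. Therefore, for $1\leq j\leq J$, the maximum of $|Z\cap\mathcal{Q}|_{h^{(j+1)\sigma}}$ over $j$-plates $\mathcal{Q}$ is $\approx n_j$.

Fix $2\leq j<J$, a $j$-plate $\mathcal{Q}$ attaining this maximum, and $z\in Z\cap\mathcal{Q}$. The set $Z$ has diameter $\lap h^\sigma$, and $|Z|_{h^{2\sigma}}\approx h^{-k\sigma}$. Since $Z$ lies within $h^{2\sigma}$ of the $k$-dimensional space $V$, it cannot lie in a spherical shell about $0$ of thickness $h^{\sigma+c_1}$ with $c_1>0$. So some $z'\in Z$ has $\big||z'|-|z|\big|\approx h^\sigma$. Put
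$$\mathcal{T}=A(z')^{-1}A(z)-I=\frac{|z'|^2}{|z|^2}R_{z'}R_z-I .$$
Its norm is $\lap|z-z'|\lap h^\sigma$. Since $R_{z'}R_z$ is orthogonal, its least singular value is at least $\big||z'|^2/|z|^2-1\big|\gap h^\sigma$. Moreover $\mathcal{T}$ maps $V$ to $V$ up to an error $\lap h^c$.

Let $\delta=h^{(j+2)\sigma}$ and $E=\mathcal{T}((Z\cap\mathcal{Q})-z)$. By what we have just seen, $|E|_\delta\approx n_j$, and $E$ lies in a translate of a $(j+1)$-plate dilated by a factor $\lap1$. Use Lemma~\ref{module} with $a=j\sigma$ and $b=(j+2)\sigma$, and write $D=D_z$. Then
$$|D+E|_\delta\leq|D+A(z')^{-1}A(z)D-D|_\delta\lap|D|_\delta .$$
On the other hand, $D$ meets $\gap|D|_\delta/n_{j+1}$ different $(j+1)$-plates. Translating $E$ by one point of $D$ from each of these gives sets with overlap $\lap1$. Hence
$$|D+E|_\delta\gap n_j|D|_\delta/n_{j+1}.$$
This proves (\ref{monotone}). The same argument applies to $Y$, so
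\begin{equation}\label{middle}
n_J\approx n'_J\approx h^{-k\sigma}.
\end{equation}

Finally, by Lemma~\ref{peak} there are functions $f,g$ bounded by $1$, and $J$-plates $\mathcal{Q},\mathcal{Q}'$, such that the average of $f(x)g(y)K(x,y)$ over $(X\cap\mathcal{Q})\times(Y\cap\mathcal{Q}')$ has size $\gap1$. Use (\ref{linear}) with $s=J\sigma$ and $s'=(J+1)\sigma$, noting that $1-s'=J\sigma$. The components of $u$ and $w$ along $V$ are $\lap h^{J\sigma}$. Their components along $V^\perp$ are $\lap h^{(J+1)\sigma}$, and contribute only $\lap h^\sigma$ to the phase $u\cdot w/h$. So we may project to $V$ and apply (\ref{sieve}) in dimension $k$. This gives
$$1\lap\frac{h^{-k\sigma}}{n_Jn_J'},$$
which contradicts (\ref{middle}). $\Box$

\medskip
{\em Remark:} Theorem~\ref{fup} bounds the operators in (\ref{reduction}). Stereographic projection changes the kernel $|x-y|^{2i/h}$ only by unimodular functions of $x$ and of $y$. The smooth amplitude is removed by expanding it in a Fourier series. Then write $\R^m$ as a union of translates of $h\mathbb{Z}^m$. If the intersections of $X_+$ and $X_-$ with all such translates satisfy the hypotheses of Theorem~\ref{fup}, we obtain
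\begin{equation}\label{continuous}
\|1_{X_+}\mathcal{B}_h1_{X_-}\|\lesssim h^{m/2}\cdot h^{-m/2+\epsilon}=h^\epsilon .
\end{equation}

\section{Proof of Theorem~\ref{main}}

We first show that if the entropy is close to $m/2$, then the past determines the future. We then find a positive proportion of the mass to which Theorem~\ref{fup} applies.

\medskip
{\em Proof of Theorem~\ref{main}:} Set $\kappa_0=1/48$, and let $\epsilon$ be given by Theorem~\ref{fup} for $\kappa=\kappa_0/3$. Fix $L=3\ell$ with $\ell$ an integer and $2m/L\leq\epsilon/2$. These numbers depend only on $m$, and so will all constants in the $O(\cdot)$ terms below. Suppose that $h_{KS}(\mu)\leq\frac m2+\eta$, and construct the observables of section~\ref{observables}. By (\ref{mean}), $\bar\theta\leq\frac m2+2\eta$. We will show that $\eta$ is bounded below.

For $x\in[0,m]^L$ write $x^\dagger=(m-x_{L-1},\dots,m-x_0)$. Put $G=P^\dagger$, so that $F_j=\Theta_j$ and $G_j=m-\Theta_{j-L}$. Lemma~\ref{volume} says that
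\begin{equation}\label{order}
1(F_j<\alpha)\,1(G_j>\alpha)=0\qquad\text{for all }j\text{ and }\alpha .
\end{equation}

Let $f$ be continuous and nondecreasing in each variable, and let $t<t'$. If $f(x)\leq t$ and $f(y)\geq t'$, then $x_j<y_j$ for some $j$. By compactness, we can cut $\{f\leq t\}$ and $\{f\geq t'\}$ into finitely many pieces so that each pair of pieces is separated in this way by one coordinate and one threshold $\alpha$. Then (\ref{order}) gives $1(f(F)\leq t)\,1(f(G)\geq t')=0$. Hence $1(f(G)>t)\leq1(f(F)>t)$ for all $t$. Integrating in $t$, we get
$$f(G)\leq f(F).$$

In particular $N=\sum_j(F_j-G_j)$ is a nonnegative operator. Its expectation is $\langle N\psi,\psi\rangle=L(2\bar\theta-m)\leq4L\eta$, so also $\bar\theta\geq m/2$. Now let $f$ be any real function that is $C$-Lipschitz in each variable. Both $C\sum x_j+f$ and $C\sum x_j-f$ are nondecreasing, so
$$0\leq CN+f(F)-f(G)\leq2CN .$$
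A nonnegative operator $N'$ satisfies $\|N'\psi\|^2\leq\|N'\|\langle N'\psi,\psi\rangle$. Applying this to $CN$ and to the middle operator, we conclude that
\begin{equation}\label{transfer}
\|f(F)\psi-f(G)\psi\|=O(C\sqrt\eta).
\end{equation}

\medskip
Next define
$$H(x)=\min_{1\leq p\leq\ell}\frac{m+x_0+\dots+x_{p-1}}{p}.$$
Fix a Lipschitz function $\phi$ of $H(x)$, with values in $[0,1]$, that vanishes where $H\leq\kappa_0$ and equals $1$ where $H\geq2\kappa_0$. The operators $\phi(F)$ and $\phi(P)$ are functions of the commuting family $\Theta_{-\ell},\dots,\Theta_{\ell-1}$. We claim that
\begin{equation}\label{positive}
\langle\phi(F)\psi,\phi(P)\psi\rangle\geq\tfrac14 .
\end{equation}

Regard $\Theta_0,\dots,\Theta_{L-1}$ as random variables. Call $i\in[\ell,2\ell)$ {\em bad} if, for some $1\leq p\leq\ell$, one of the sums
$$m+\Theta_i+\dots+\Theta_{i+p-1},\qquad m+\Theta_{i-1}+\dots+\Theta_{i-p}$$
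is less than $2\kappa_0p$. In the first case $i$ is the left endpoint of an interval on which the average of $\Theta$ is less than $2\kappa_0$. In the second case it is the right endpoint of such an interval, because $\Theta_i\leq m$. Choosing greedily, we cover the bad indices of each kind by disjoint intervals of this sort inside $[0,L)$. Therefore
$$\sum_{i\text{ bad}}\Theta_i\leq4\kappa_0L=\ell/4 .$$
By shift invariance, the probability $\pi$ that $i$ is not bad does not depend on $i$. Taking expectations gives $\ell m/2\leq\ell\bar\theta\leq\ell/4+\ell m\pi$, so $\pi\geq1/4$. Shifting $i$ to $0$ proves (\ref{positive}).

\medskip
Write $\bar x$ for the mean of the coordinates of $x$. Using a Lipschitz partition of unity in $\bar x$, decompose
$$\phi(x)\phi(x^\dagger)=\sum_\nu f_\nu(x)$$
into $O(1)$ terms, with $\bar x$ varying by at most $\epsilon/2$ on the support $S_\nu$ of $f_\nu$. We claim that
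\begin{equation}\label{orthogonal}
f_\nu(F)f_\nu(G)=0 .
\end{equation}
Note that $f_\nu(G)$ is a function of $P$ supported in $S_\nu^\dagger$. Every $x\in S_\nu\cup S_\nu^\dagger$ has $H(x^\dagger)\geq\kappa_0$. So the sum of its last $p$ coordinates is at most $(m-\kappa_0)p+m$ for $p\leq\ell$, and hence at most $(m-\kappa)p+m$ for all $p\leq L$.

Let $X\subset X_+(S_\nu)$ and $Y\subset X_-(S_\nu^\dagger)$ be sets whose points are $\gtrsim h$ apart. Given $1\leq R\leq h^{-1}$, take the least $p\geq1$ with $R\leq h^{-p/L}$. By Lemma~\ref{counting}(a), a ball of radius $Rh$ contains at most
$$h^{-m(1-\rho)-2m/L-o(1)}R^{m-\kappa}$$
points of $X$ or of $Y$. Also $\bar x+\bar y\leq m+\epsilon/2$ for $x\in S_\nu$ and $y\in S_\nu^\dagger$. So the same lemma gives
$$\#X\cdot\#Y\leq h^{-m-\epsilon/2-2m(1-\rho)-o(1)} .$$
The sets $X$ and $Y$ are a fixed distance apart because $\Omega$ is small. For $\rho$ close to $1$, the hypotheses of Theorem~\ref{fup} therefore hold, also with $h/w$ in place of $h$. Now (\ref{continuous}) and Lemma~\ref{counting}(b) give (\ref{orthogonal}).

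By (\ref{orthogonal}) and (\ref{transfer}), the vectors $f_\nu(F)\psi$ and $f_\nu(G)\psi$ are orthogonal and are $O(\sqrt\eta)$ apart. So each has norm $O(\sqrt\eta)$. Summing over $\nu$, we get
$$\langle\phi(F)\psi,\phi(F^\dagger)\psi\rangle=O(\sqrt\eta).$$
But (\ref{transfer}) also gives $\phi(F^\dagger)\psi=\phi(G^\dagger)\psi+O(\sqrt\eta)$, and $G^\dagger=P$. Comparing with (\ref{positive}), we find $\frac14=O(\sqrt\eta)$. Thus $\eta$ is bounded below by a positive constant depending only on $m$. $\Box$

\end{document}
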